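\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\hh}{\mathsf h}
\newcommand{\dd}{\mathsf d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rank_+}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

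\title{The extension complexity of smooth convex bodies\\ without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the smoothness of a convex body in $\R^d$ governs the size of the linear programs that approximate it. If the boundary is of class $C^s$, $s\ge2$, then the body is within Hausdorff distance $\delta$ of a projection of a polyhedron with $\delta^{-(d-1)/(2s)-o(1)}$ facets, and this exponent is optimal. The curvature may vanish on an arbitrary set, and the boundary may contain flat pieces of any dimension. The proof replaces the boundary locally by polynomials. An inequality for polynomials that depends only on the degree is used to count the Macbeath regions near a supporting hyperplane, and a hashing argument turns this count into a nonnegative factorization of the slack matrix.
\end{abstract}

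\tableofcontents

\section{Introduction}

\subsection{Main results}

To optimize over a convex body by linear programming, one replaces it by a nearby polytope, and one is free to describe that polytope using extra variables. The main result of this paper is the optimal size of such a description in terms of the regularity of the body.

The \emph{extension complexity} $\xc(P)$ of a polytope $P$ is the least number of inequalities needed to describe a polyhedron that projects onto $P$. Equations are not counted. Given a convex body $K\subset\R^d$, $d\ge2$, we set
\[
 \xc_\delta(K)=\min\{\xc(P):\ P\text{ is a polytope and } d_H(P,K)\le\delta\},
\]
where $d_H$ is the Hausdorff distance. The dimension is fixed throughout, and $\delta\to0$.

Without extra variables, $O(\delta^{-(d-1)/2})$ inequalities always suffice \cite{Dud74,BI75}. This many are necessary for every smooth body of positive curvature \cite{Gru93}, so higher smoothness is of no use. With extra variables, Ben-Tal and Nemirovski \cite{BN01} showed that the ball needs only $O(\log(1/\delta))$ inequalities. Their construction folds the ball along its reflection symmetries, and it leaves open what happens for a smooth body with no symmetry. Informally, our answer is as follows.

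\begin{enumerate}
\item A $C^s$ boundary is described to accuracy $\delta$ by about $\delta^{-(d-1)/s}$ polynomial pieces. The number of inequalities needed is at most the square root of this, up to a factor $\delta^{-o(1)}$, however degenerate the curvature may be.
\item The square root is necessary, already for small perturbations of the ball.
\end{enumerate}

\subsubsection{The upper bound}

Let $s\ge2$ be real, and let $k$ be the largest integer less than $s$. A function is of class $C^s$ if its derivatives of order $k$ are H\"older continuous with exponent $s-k$. A body has $C^s$ boundary if the boundary is locally the graph of such a function.

\begin{theorem}\label{t:upper}
Let $K\subset\R^d$ be a convex body with $C^s$ boundary, $s\ge2$. For every $\eps>0$ there is a constant $C=C(K,s,\eps)$ such that
\[
 \xc_\delta(K)\le C\,\delta^{-\frac{d-1}{2s}-\eps}\qquad\text{for all }0<\delta<1 .
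\]
\end{theorem}

\begin{corollary}\label{c:smooth}
If $K$ has $C^\infty$ boundary, then $\xc_\delta(K)=\delta^{-o(1)}$.
\end{corollary}

\begin{remark}
The approximation can be made inner or outer by a dilation of ratio $1+O(\delta)$. We do not track the dependence of the constants on $d$, and we do not know whether $\delta^{-\eps}$ can be replaced by a power of $\log(1/\delta)$.
\end{remark}

\subsubsection{The lower bound}

\begin{theorem}\label{t:lower}
For every $s\ge2$ there is a convex body $K\subset\R^d$ with $C^s$ boundary and positive curvature, and a constant $C$, such that for all small $\delta$
\[
 \xc_\delta(K)\ge \delta^{-\frac{d-1}{2s}}\log^{-C}(1/\delta).
\]
Moreover, for every function $\varphi(\delta)=\delta^{-o(1)}$ there is a convex body with $C^\infty$ boundary such that $\xc_\delta(K)\ge\varphi(\delta)$ for all small $\delta$.
\end{theorem}

Thus the exponent for the class $C^s$ is exactly $(d-1)/(2s)$. Theorem~\ref{t:lower} is a counting argument of a known type, and nearly all of our work goes into Theorem~\ref{t:upper}.

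The difficulty there comes from the flat parts of the boundary. We factor the slack matrix one scale at a time. At each scale a boundary point determines a small box inside $K$, and a supporting hyperplane determines the list of all boxes that are close to it. If the curvature is positive, the list is short. In general its length can be a power of $1/\delta$. What saves us is that a long list must consist of large boxes, and large boxes can be checked against a sparse subset of the polynomial pieces. Smoothness allows us to derive this trade-off from the following inequality. For a convex set $\Omega$ and $y\in\Omega$, let
\[
 M_\Omega(y)=\{v:\ y+v\in\Omega\text{ and }y-v\in\Omega\}
\]
be the Macbeath region at $y$, translated to the origin.

\begin{lemma}\label{l:integral}
For every convex body $\Omega\subset\R^n$ and every $\rho>0$,
\[
 \int_{\{y\in\Omega:\ \dist(y,\partial\Omega)\ge\rho\}}\frac{dy}{|M_\Omega(y)|^{2}}\le \frac{C_n}{\rho^{n}} .
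\]
\end{lemma}

\subsection{Literature overview}

\subsubsection{Lifts of convex sets}

Yannakakis \cite{Yan91} identified the extension complexity of a polytope with the nonnegative rank of its slack matrix. The version for approximations is in \cite{BFPS15}, and \cite{FGPST22} is a survey. Barvinok and Veomett \cite{BV08} proposed the study of approximation of general convex bodies by projections of polytopes. Litvak, Rudelson and Tomczak-Jaegermann \cite{LRT14} obtained nearly sharp bounds when the dimension is large and the accuracy is low. We consider the opposite regime.

In fixed dimension, the construction of \cite{BN01} was extended to other reflection symmetries by Kaibel and Pashkovich \cite{KP11}. Shitov \cite{Shi14} proved that every $m$-gon has extension complexity $O(m^{2/3})$, which gives $\xc_\delta(K)=O(\delta^{-1/3})$ in the plane. Generic $m$-gons need $\Omega(\sqrt m)$ inequalities \cite{FRT12}; see \cite{BHKL26} for a recent account of this gap. We know of no bound in the literature, for general bodies, whose exponent improves with $s$.

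\subsubsection{Comparison to closely related work}

The closest result is that of Kwan, Sauermann and Zhao \cite{KSZ22}. They prove that a random polytope with $m$ vertices on the sphere has extension complexity $\Theta(\sqrt m)$. With $m\approx\delta^{-(d-1)/2}$, this corresponds to the exponent of Theorem~\ref{t:upper} at $s=2$. Their method subtracts from the slack matrix a term that is exact on nearby pairs and harmless on distant ones. We iterate a step of this kind over all scales. Their proof relies on the roundness of the sphere to keep the number of neighbouring caps bounded, and this is what fails for us.

We borrow several other ideas. The link between Boolean computation and the nonnegative rank of the Hamming distance is due to Hrube\v s \cite{Hru20}, following Karchmer and Wigderson \cite{KW90}. The square root cost of an arbitrary Boolean function is due to Hrube\v s and Talebanfard \cite{HT21}. Lemma~\ref{l:boolean} is a version of these two facts. Macbeath regions \cite{Mac52} are a standard tool in polytope approximation \cite{BL88}, and Lemma~\ref{l:integral} is an integral form of the volume-sensitive counts in \cite{AFM12,AAFM22}. Replacing a smooth object locally by polynomials, in order to use estimates that depend only on the degree, goes back to Yomdin \cite{Yom87}. The proof of Theorem~\ref{t:lower} uses the rounding argument of Rothvo\ss{} \cite{Rot13}.

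\subsection*{Plan of this paper}

Section~\ref{s:reduction} reduces Theorem~\ref{t:upper} to a statement about convex functions, Proposition~\ref{p:local}. Section~\ref{s:main} proves that proposition, assuming three geometric and two combinatorial lemmas. The geometric lemmas are proved in Sections~\ref{s:frames} and~\ref{s:count}, and the combinatorial ones in Section~\ref{s:guess}. Section~\ref{s:lower} contains the proof of Theorem~\ref{t:lower}.

\section{Reduction to a convex function}\label{s:reduction}

\subsection{Nonnegative rank}

A \emph{kernel} is a function $F(x,y)$ of a row $x$ and a column $y$. Its nonnegative rank $\rk F$ is the least number of products $a(x)b(y)$, with $a,b\ge0$, whose sum is $F$. It is subadditive under sums, and under partitions of the domain into rectangles. If $F\ge0$ depends on the row, or on the column, only through a quantity with $R$ values, then $\rk F\le R$.

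\begin{lemma}\label{l:rank}
Let $F(x,y)=\sum_{i=1}^l a_i(x)b_i(y)$, and suppose $\sum_i\|a_i\|_\infty\|b_i\|_\infty\le\theta$.
\begin{enumerate}[(a)]
\item We have $\rk(\theta\pm F)\le 2l+1$.
\item If $F\ge\eta>0$, then $\rk F\le C_l(\theta/\eta)^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $\|a_i\|_\infty=1$. For (a), use $2(\beta+ab)=(1+a)(\beta+b)+(1-a)(\beta-b)$ with $\beta=\|b\|_\infty$. For (b), split the rows according to the cube of side $\eta/\theta$ that contains $a(x)$. Every vertex of such a cube has a nonnegative inner product with every $b(y)$, and $a(x)$ is a convex combination of the $2^l$ vertices.
\end{proof}

\subsection{Proof of Theorem~\ref{t:upper}}

Let $n=d-1$, and let $\B_R$ be the closed ball of radius $R$ about the origin of $\R^n$.

\begin{proposition}\label{p:local}
Fix $\eps\in(0,1)$, $A\ge1$, and a convex function $f\in C^s(\B_5)$ with $|f|\le1/2$. The following holds for all small $\delta$. Let $X\subset\B_1$, and let $Y$ be a set of affine functions $\ell$ with $-1/2\le\ell\le f$ on $\B_5$. Suppose $|X|,|Y|\le\delta^{-A}$. Then there is $\eta\in[0,\delta^{1-\eps}]$ such that, on $X\times Y$,
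\[
 \rk\big(f(x)-\ell(x)+\eta\big)\le\delta^{-\frac n{2s}-6\eps}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Let $h_K$ be the support function of $K$. Take as rows a $\delta$-net of points $p\in\partial K$, and as columns a $\delta$-net of unit vectors $\omega$. Cover $\partial K$ by finitely many affine charts. In each one, a piece of $\partial K$ is the graph of a convex function $f\in C^s(\B_5)$, with $K$ above it, and the parts over $\B_1$ cover $\partial K$.

On such a graph the slack $h_K(\omega)-\omega\cdot p$ equals $a_\omega f(x)-\ell_\omega(x)\ge0$, with $\ell_\omega$ affine. If it vanishes somewhere over $\B_1$, then $\omega$ is the outer normal there, so $a_\omega>0$. By compactness there is $c>0$ such that, for each $\omega$, either $a_\omega\ge c$ or the slack is at least $c$ over $\B_1$. On columns of the second kind, Lemma~\ref{l:rank}(b) gives bounded rank. On columns of the first kind we apply Proposition~\ref{p:local} to small fixed multiples of $f$ and $\ell_\omega/a_\omega$. Summing over the charts, we obtain
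\[
 h_K(\omega)+\eta-\omega\cdot p=\langle a(p),b(\omega)\rangle,\qquad a(p),\,b(\omega)\in\R^R_{+},
\]
with $\eta\le C\delta^{1-\eps}$ and $R\le C\delta^{-n/(2s)-6\eps}$.

Let $P$ be the set of $z\in\R^d$ for which some $a\in\R_+^R$ satisfies $h_K(\omega)+\eta-\omega\cdot z=\langle a,b(\omega)\rangle$ for all columns $\omega$. Then $\xc(P)\le R$. The set $P$ contains all the rows, and it satisfies $\omega\cdot z\le h_K(\omega)+\eta$ for all the columns. Hence $d_H(P,K)\le C\delta^{1-\eps}$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Factorization of the local slack matrix}\label{s:main}

This section proves Proposition~\ref{p:local}. The outline is as follows. At scale $h$, the row $x$ determines a box of height about $h$ in the epigraph of $f$. The column $\ell$ tries to guess this box from a short message. Using the guess, we define a kernel of small rank and of size about $h$. It equals the true slack on pairs whose slack is at most $h$, and it contains a penalty for wrong guesses. We then show that the difference of the kernels at two consecutive scales has small nonnegative rank.

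Throughout, $\delta$ is small, and constants may depend on $f,s,\eps,A$. Put
\[
 N=\lceil\log_2(1/\delta)\rceil,\qquad \lambda=\lceil\eps N\rceil .
\]
Let $r\asymp\delta^{1/s}$ be a power of two so small that, for $x\in\B_4$, the function $f$ is within $\delta$ of its Taylor polynomial of degree $k$ at $x$ on the ball $B(x,2\sqrt n\,r)$. We write
\[
 F\succeq G\quad\text{if}\quad \rk(F-G)\le N^{O(1)}\,2^{5\lambda}r^{-n/2}.
\]
Such relations may be added, or glued over rectangles, $N^{O(1)}$ times. The scales are
\[
 h_j=L^{-j},\qquad 0\le j\le J,
\]
where $L=N^{O(1)}$ is a power of two to be chosen, and $J$ is the largest index with $h_J\ge8\delta$.

\subsection{Boxes in the epigraph}

Write points of $\R^d$ as $p=(z,x)\in\R\times\R^n$, with the vertical coordinate first. Let $\pi p=x$ and $\e=(1,0)$. Define
\[
 E=\{(z,x):\ x\in\B_4,\ z\ge f(x)\},\qquad \dep(p)=z-f(x),\qquad \sigma_\ell(p)=z-\ell(x).
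\]
Thus $\sigma_\ell\ge0$ on $E$ for all $\ell\in Y$. We abbreviate $M(p)=M_E(p)$.

Fix orthogonal coordinates in $\R^n$, and call the dyadic cubes of side $r$ that meet $\B_4$ \emph{patches}. By rounding and shifting Taylor polynomials, we find a function $\tilde f$ with $f\le\tilde f\le f+4\delta$ that is a polynomial of degree at most $k$ on each patch. Its coefficients are binary fractions with $O(N)$ digits. Let $\tilde E$ be its epigraph over $\B_4$, so that
\begin{equation}\label{e:Etilde}
 \{p\in E:\ \dep(p)\ge4\delta\}\subset\tilde E\subset E .
\end{equation}

A \emph{frame} is an affine map $\gamma(p)=UDp+\beta$ of $\R^d$. Here $U$ is an upper triangular integer matrix with unit diagonal, $D=\diag(2^{a_0},\dots,2^{a_n})$ with $a_i\in\Z$, and $\beta\in\Z^d$. We call $D$ the diagonal of $\gamma$. The \emph{box} of $\gamma$ is
\[
 \gamma^{-1}([-1,1]^d)=c_\gamma+\Pi_\gamma,\qquad c_\gamma=\gamma^{-1}(0).
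\]
We also set
\[
 \Sigma_\gamma=\pi\Pi_\gamma+[-r,r]^n,\qquad V_D=\prod_{i=1}^n\max\{2^{-a_i},r\}.
\]
For $T\ge2$, let $\cG_T$ be the set of all maps $g=\gamma'\gamma^{-1}$, with $\gamma,\gamma'$ frames, such that both $g$ and $g^{-1}$ send $[-1,1]^d$ into $[-T,T]^d$.

\begin{lemma}\label{l:frames}
There is a constant $C_d$ with the following properties.
\begin{enumerate}[(a)]
\item For every $p\in\R^d$ and every convex body $M=-M$, there is a frame with $|\gamma(p)|_\infty\le1/2$ and $\Pi_\gamma\subset M\subset C_d\Pi_\gamma$.
\item We have $|\cG_T|\le T^{C_d}$. The entries of any $g\in\cG_T$ are binary fractions with $O(\log T)$ digits.
\end{enumerate}
\end{lemma}

Fix an integer $T_0>16C_d$, and let $\kappa=N^{O(1)}$ be a power of two to be fixed in the proof of Lemma~\ref{l:chain}. A frame $\gamma$ with diagonal $D$ is \emph{admissible at level $j$} if:
\begin{enumerate}[(A1)]
\item $|\pi c_\gamma|\le2$ and $c_\gamma-h_j\e\in\tilde E$;
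\item the vertices of its box lie in $\tilde E$;
\item there is no $\xi\in\frac12\Z^d$ with $|\xi|_\infty=T_0$ for which both points $\gamma^{-1}(\pm\xi)$ lie in $\tilde E$;
\item $|\Sigma_\gamma|\le\kappa V_D$.
\end{enumerate}
Conditions (A2) and (A3) say that the box is comparable to a Macbeath region, and they involve a bounded number of values of $\tilde f$. Each row has a chain of admissible frames.

\begin{lemma}\label{l:chain}
\begin{enumerate}[(a)]
\item If $\gamma$ is admissible, then $\Pi_\gamma\subset M(c_\gamma)\subset4T_0\Pi_\gamma$.
\item The set $X$ can be split into $O(N)$ parts, each with its own orthogonal coordinates in $\R^n$, so that the following holds. For each $x\in X$, with $p=(f(x),x)$, there are frames $\gamma_0,\dots,\gamma_J$ such that $\gamma_j$ is admissible at level $j$, and
\begin{equation}\label{e:chain}
 |\gamma_j(p+4h_j\e)|_\infty\le\tfrac12,\qquad|\gamma_j(p)|_\infty\le C,\qquad\gamma_{j+1}\gamma_j^{-1}\in\cG_{CL}.
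\end{equation}
\end{enumerate}
\end{lemma}

Each column has a list of frames. Let $\cL_{j,D}(\ell)$ be the set of frames $\gamma$ with diagonal $D$ that are admissible at level $j$ and satisfy $\sigma_\ell(c_\gamma)\le Lh_j$. The next lemma is the trade-off described in the introduction.

\begin{lemma}\label{l:list}
For all $\ell\in Y$, $j$ and $D$,
\[
 |\cL_{j,D}(\ell)|\le CL^C\min\{r^{-n/2},\ \kappa V_D\,r^{-n}\}.
\]
\end{lemma}

\subsection{Guessing a string from a list}

All bit strings below have length $O(N)$. A map between strings is \emph{simple} if each output bit is given by a Boolean formula of size $N^{O(1)}$, with arbitrary gates of fan-in two. A composition of boundedly many simple maps is simple. Addition, multiplication and comparison of integers are simple, since they have circuits of depth $O(\log N)$ \cite[Chapter~3]{Weg87}.

Fix a large integer $t$. A \emph{hash} is a uniformly random polynomial $\hh$ of degree less than $t$ over a field with $2^{CN}$ elements, viewed as a map on strings. Its values at any $t$ distinct points are independent and uniform. It is simple, because each output bit is a polynomial over $\mathbb F_2$ of degree less than $t$. Let $b$ be the least multiple of $\lambda$ with $2^b\ge2^{3\lambda}r^{-n/2}$. Then $2^{b+\lambda}\le2^{5\lambda}r^{-n/2}$.

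Suppose each row $x$ has a string $u(x)$, and each column $y$ has a list $\cL(y)$ of at most $2^{b-2\lambda}$ strings. The \emph{scheme} $(u,\cL,\hh)$ is the following exchange.
\begin{enumerate}
\item The row reveals its \emph{key}, the first $b$ bits of $\hh(u)$. We will see that, with high probability, each key is shared by at most $2t$ members of each list.
\item For each pair of members of $\cL(y)$ with this key, the column names the first position where they differ. The row reveals its bits in these positions.
\item The \emph{guess} $u'(x,y)$ is the unique member of $\cL(y)$ that agrees with everything revealed. If there is none, we put $u'=\perp$.
\end{enumerate}
The possible exchanges split the domain into $2^bN^{O(1)}$ rectangles. On each of them, the revealed bits are constant and $u'$ depends only on the column. If $u(x)\in\cL(y)$, then $u'=u$. The \emph{penalty} $H(x,y)$ is the Hamming distance between $(u,\hh(u))$ and $(u',\hh(u'))$, and we put $H=1$ if $u'=\perp$.

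A function $F(x,y,v')$, where $v'$ is a string or $\perp$, is \emph{$\theta$-bounded} if
\[
 F(x,y,v')=\sum_{i\le N^{O(1)}}a_i(x)\,b_i(y,v'),\qquad\sum_i\|a_i\|_\infty\|b_i\|_\infty\le\theta .
\]

In the next two lemmas, the weight $w=N^{O(1)}$ depends only on $\eps$, $t$, and the bounds on string lengths and formula sizes. The schemes are well defined, and the conclusions hold, outside an event of probability $\delta^{\eps t-C}$, where $C$ does not depend on $t$. The first lemma lets us pass from one key to another without revealing both at once.

\begin{lemma}\label{l:transfer}
Let $\phi$ be simple, put $\phi(\perp)=\perp$, and let $\hh,\hh'$ be independent hashes. Let $u',H$ be the guess and penalty of $(u,\cL,\hh)$, and let $v',H'$ be those of $(\phi(u),\phi(\cL),\hh')$. If $F$ is $\theta$-bounded and $\mu\ge0$, then
\[
 F(x,y,\phi(u'))+w(\theta+\mu)H\ \succeq\ F(x,y,v')+\mu H' .
\]
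This remains true if the second scheme uses a key of length $b'\le b$, provided its lists have at most $2^{b'-2\lambda}$ members.
\end{lemma}

The second lemma lets us consult an arbitrary table, if the table is small compared with the lists.

\begin{lemma}\label{l:lookup}
Let $q_1,\dots,q_l$ be a bounded number of simple maps into a set $Z$ of strings, and let $\tau$ be any map from $Z$ to strings. Let $\Phi(u)\in\{0,1\}$ be a simple function of $(u,\tau(q_1(u)),\dots,\tau(q_l(u)))$. Suppose the lists have at most $m\le2^{b-2\lambda}$ members, and $m|Z|\le2^\lambda r^{-n}$. Then, for the scheme $(u,\cL,\hh)$,
\[
 wH\ \succeq\ \mathbf 1\{u'\ne\perp\text{ and }\Phi(u')\ne\Phi(u)\}.
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{p:local}}

We may restrict the rows to one of the parts in Lemma~\ref{l:chain}(b).

\medskip\noindent\textbf{Step 1. The kernels $P_j$.}
Consider a frame $\gamma_j(x)$, or a member $\gamma$ of a list. Its center has depth at least $8\delta$ by (A1). By Lemma~\ref{l:chain}(a), its box contains a ball of radius $c\delta$. The box also lies in the ball of radius $CL\le1/\delta$ about the origin. Hence the entries of the frame are binary fractions with $O(N)$ digits, and we identify frames with strings. For $g\in\cG_{CL}$, the map $\gamma\mapsto g\gamma$ is simple. The exponents in these statements do not depend on $L$.

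Let $\hh_0,\dots,\hh_J$ be independent hashes. On the rows for which $\gamma_j$ has a given diagonal $D$, consider the scheme $(\gamma_j,\cL_{j,D},\hh_j)$. There are $N^{O(1)}$ diagonals, and the lists have at most $2^{b-2\lambda}$ members by Lemma~\ref{l:list}. Let $\gamma_j'$ and $H_j$ be the guess and the penalty. With $p=(f(x),x)$, define
\[
 F_j(x,\ell,\gamma')=
 \begin{cases}
 \sigma_\ell\big(\gamma'^{-1}\gamma_j(p)\big)&\text{if }\gamma'\in\cL_{j,D}(\ell)\text{ and }\sigma_\ell(c_{\gamma'})\le20h_j,\\
 h_j&\text{otherwise.}
 \end{cases}
\]
In the first case the affine function $\sigma_\ell\circ\gamma'^{-1}$ is nonnegative on $[-1,1]^d$, so its coefficients are at most $20h_j$ in absolute value. By \eqref{e:chain}, $F_j$ is therefore $C_0h_j$-bounded, with $d+1$ terms, for a constant $C_0\ge1$. Set
\[
 P_j(x,\ell)=F_j(x,\ell,\gamma_j')+\mu h_jH_j,\qquad \mu=w\big(C_0+(C_0+1)(w+1)\big).
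\]
Let $I=O(N)$ bound the penalties, put $\Theta=C_0+\mu I$, and choose $L\ge2\Theta+20$. This is not circular, since $w$ does not depend on $L$. By Lemma~\ref{l:rank}(a), on each rectangle of the scheme at level $j$,
\begin{equation}\label{e:Pbounded}
 \rk(\Theta h_j-P_j)\le N^{O(1)},\qquad \rk(P_j+C_0h_j)\le N^{O(1)}.
\end{equation}

We will use the following observation. Let $\gamma'$ be admissible, with the same diagonal as $\gamma_j$. The linear part of $\gamma'^{-1}\gamma_j$ is upper triangular with unit diagonal, so it fixes $\e$. By \eqref{e:chain}, the map $\gamma'^{-1}\gamma_j$ sends $p+4h_j\e$ into $c_{\gamma'}+\frac12\Pi_{\gamma'}$. Since $\sigma_\ell\ge0$ on the box of $\gamma'$, this gives
\begin{equation}\label{e:virtual}
 \sigma_\ell\big(\gamma'^{-1}\gamma_j(p)\big)\ge\tfrac12\sigma_\ell(c_{\gamma'})-4h_j .
\end{equation}

Taking $j=0$ and $\gamma'=\gamma_0$, and using $\sigma_\ell(p)\le1$, we find $\sigma_\ell(c_{\gamma_0})\le10$. Thus the guess at level $0$ is always correct, and $P_0=f(x)-\ell(x)$. By \eqref{e:Pbounded}, we have $P_J+C_0h_J\succeq0$. Also, $C_0h_J\le8C_0L\delta\le\delta^{1-\eps}$. The proposition will therefore follow by telescoping once we show that
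\begin{equation}\label{e:step}
 P_j\succeq P_{j+1}\qquad\text{for }0\le j<J.
\end{equation}

\medskip\noindent\textbf{Step 2. Moving the guess to the next level.}
Restrict to the rows for which $\gamma_j$ has a given diagonal $D$ and $\gamma_{j+1}\gamma_j^{-1}$ equals a given $g\in\cG_{CL}$. There are $N^{O(1)}$ such classes, and in each one the diagonal $D'=\diag(2^{a_i'})$ of $\gamma_{j+1}$ is fixed. Let $\gamma^*$ and $H^*$ be the guess and penalty of the scheme $(\gamma_{j+1},\,g\cL_{j,D},\,\hh_{j+1})$. Put $F^*=F_j(x,\ell,g^{-1}\gamma^*)$. Lemma~\ref{l:transfer}, with $\phi(\gamma)=g\gamma$, gives
\begin{equation}\label{e:moved}
 P_j\succeq F^*+(C_0+1)(w+1)h_jH^* .
\end{equation}

\medskip\noindent\textbf{Step 3. Testing admissibility.}
Let $\chi$ be the indicator that $\gamma^*\ne\perp$ and $\gamma^*$ is not a frame admissible at level $j+1$. We claim that
\begin{equation}\label{e:chi}
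 wH^*\succeq\chi .
\end{equation}

The map $\gamma^*$ has diagonal $D'$, and testing whether it is a frame is simple. If it is a frame, then the points in (A1)--(A3) are simple functions of it, because $U^{-1}$ is a polynomial in the entries of $U$. So is the volume in (A4), which is a sum of absolute values of determinants. The horizontal coordinates of the points in (A1)--(A3) lie in the grid $\prod_{i=1}^n2^{-a_i'-1}\Z$.

Let $Z$ consist of the patches that meet this grid, together with a dummy element. Since $2^{-a_i'}\le4$ for $i\ge1$, we have $|Z|\le C/V_{D'}$. Let $q_1,\dots,q_l$ send a string to the patches of its test points. The dummy is used if the string is not a frame with diagonal $D'$, or if the point is not over $\B_4$. Let $\tau$ list the coefficients of $\tilde f$ on a patch. Admissibility is then a function $\Phi$ of the form required in Lemma~\ref{l:lookup}. As $V_D\le(CL)^nV_{D'}$, the bound $m$ given by Lemma~\ref{l:list} satisfies
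\[
 m|Z|\le N^{O(1)}\,\frac{V_D}{V_{D'}}\,r^{-n}\le2^\lambda r^{-n}.
\]
Since $\gamma_{j+1}$ is admissible, Lemma~\ref{l:lookup} gives \eqref{e:chi}.

\medskip\noindent\textbf{Step 4. Comparison with $P_{j+1}$.}
By \eqref{e:moved} and \eqref{e:chi}, it remains to show that
\begin{equation}\label{e:last}
 F^*+(C_0+1)h_j(H^*+\chi)\succeq P_{j+1}.
\end{equation}
The scheme of Step~2 and the scheme at level $j+1$ have the same key. Their common refinement therefore has $2^bN^{O(1)}$ rectangles. We split each rectangle into the following cases, which depend only on the column. In each case we show that the difference in \eqref{e:last} has nonnegative rank $N^{O(1)}$.

\emph{Case 1: $\gamma^*=\perp$, or $\gamma^*$ disagrees with a bit revealed in either scheme, or $\chi=1$.} Then $H^*+\chi-1$ is a sum of $O(N)$ nonnegative kernels of rank one. So it suffices to consider
\[
 F^*+(C_0+1)h_j-P_{j+1}=(F^*+C_0h_j)+(h_j-P_{j+1}).
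\]
We conclude by Lemma~\ref{l:rank}(a) and \eqref{e:Pbounded}, since $\Theta h_{j+1}\le h_j$.

In the remaining cases $\gamma^*$ is admissible at level $j+1$, and it agrees with all revealed bits. Write $\gamma^*=g\gamma'$ and $\sigma^*=\sigma_\ell(c_{\gamma^*})$.

\emph{Case 2: $\sigma_\ell(c_{\gamma'})>20h_j$.} Then $F^*=h_j$, and we conclude by \eqref{e:Pbounded}.

Outside Cases 1 and 2, the identity $\gamma'^{-1}\gamma_j=(\gamma^*)^{-1}\gamma_{j+1}$ and \eqref{e:virtual} give
\begin{equation}\label{e:Fstar}
 F^*=\sigma_\ell\big((\gamma^*)^{-1}\gamma_{j+1}(p)\big)\ge\tfrac12\sigma^*-4h_{j+1}.
\end{equation}

\emph{Case 3: $\sigma^*>Lh_{j+1}$.} Then $F^*-\Theta h_{j+1}\ge h_{j+1}$. By Lemma~\ref{l:rank}(b), this kernel has nonnegative rank at most $CL^{C}$. We conclude by \eqref{e:Pbounded}.

\emph{Case 4: $\sigma^*\le Lh_{j+1}$.} Now $\gamma^*\in\cL_{j+1,D'}(\ell)$. Hence $\gamma^*$ is the guess at level $j+1$, and $H_{j+1}=H^*$. As $\mu h_{j+1}\le h_j$, the penalty on the left of \eqref{e:last} absorbs the one on the right. If $\sigma^*\le20h_{j+1}$, then $F_{j+1}=F^*$ by \eqref{e:Fstar}. If $\sigma^*>20h_{j+1}$, then $F^*-F_{j+1}=F^*-h_{j+1}\ge h_{j+1}$, and Lemma~\ref{l:rank}(b) applies again.

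This proves \eqref{e:last}, and hence \eqref{e:step}. Lemmas~\ref{l:transfer} and~\ref{l:lookup} were used $N^{O(1)}$ times. If $t$ is a large enough constant, some choice of the hashes avoids all the exceptional events. The total rank is $N^{O(1)}2^{5\lambda}r^{-n/2}\le\delta^{-n/(2s)-6\eps}$. \qed

\section{Frames and Macbeath regions: the proofs of Lemmas~\ref{l:frames} and~\ref{l:chain}}\label{s:frames}

We record two properties of Macbeath regions. Since the depth is concave and nonnegative on $E$,
\begin{equation}\label{e:M1}
 \dep\ge(1-\theta)\dep(p)\quad\text{on }p+\theta M(p),\qquad0\le\theta\le1.
\end{equation}
Next, for $T>0$,
\begin{equation}\label{e:M2}
 p'\in E\cap(p+TM(p))\quad\Longrightarrow\quad M(p')\subset(T+1)M(p).
\end{equation}
Indeed, if $v\in M(p')$, then $p\pm v/(T+1)$ is a convex combination of $p'\pm v$ and $p-(p'-p)/T$.

\begin{proof}[Proof of Lemma~\ref{l:frames}]
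(a) The John ellipsoid of $M$ is the preimage of the unit ball under an upper triangular matrix $G$ with positive diagonal. Write $G=\Delta WD$. Here $\Delta$ is diagonal with entries in $[1,2)$, the matrix $W$ is upper triangular with unit diagonal, and the diagonal matrix $D$ consists of powers of two. Integer column operations give $W=W_0U$, where $U$ is an integer matrix, both factors are upper triangular with unit diagonal, and the entries of $W_0$ above the diagonal lie in $[-1/2,1/2]$.

Then $UD=(\Delta W_0)^{-1}G$, and both $\Delta W_0$ and its inverse are bounded. After multiplying $D$ by a bounded power of two, we have $\Pi_\gamma\subset M\subset C_d\Pi_\gamma$. Finally, let $\beta$ be an integer point nearest to $-UDp$.

(b) In homogeneous coordinates, $g=U'D'D^{-1}U^{-1}$ with $U,U'$ integer, upper triangular and of unit diagonal. The entries of $g$ are at most $T$ in absolute value. Its diagonal entries $2^{a_i'-a_i}$ lie in $[1/T,T]$. So all its entries are integer multiples of $2^{-\lfloor\log_2T\rfloor}$.
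\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
(a) The first inclusion follows from (A2). If the second fails, some $v\in M(c_\gamma)$ has $|UDv|_\infty=4T_0$. The set $\frac14v+\frac14\Pi_\gamma$ lies in $\frac12M(c_\gamma)$. It contains a point $(UD)^{-1}\xi$ with $\xi\in\frac12\Z^d$ and $|\xi|_\infty=T_0$. By (A1) and \eqref{e:M1}, both points $\gamma^{-1}(\pm\xi)$ have depth at least $4\delta$. In view of \eqref{e:Etilde}, this contradicts (A3).

(b) Fix $x$, and put $p_j=p+4h_j\e$. In any orthogonal coordinates, apply Lemma~\ref{l:frames}(a) to $p_j$ and $\frac18M(p_j)$, and call the resulting frame $\gamma_j$. Its center lies in $p_j+\frac1{16}M(p_j)$, and its box lies in $p_j+\frac12M(p_j)$. Conditions (A1) and (A2) follow from \eqref{e:M1} and \eqref{e:Etilde}. By \eqref{e:M2}, we have $M(c_{\gamma_j})\subset2M(p_j)\subset16C_d\Pi_{\gamma_j}$, which gives (A3).

The set $E$ is mapped into itself by upward translations, and by the homothety with center $p$ and ratio $1/L$. Therefore
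\[
 L^{-1}M(p_j)\subset M(p_{j+1})\subset M(p_j).
\]
Both $p-p_j$ and $p_{j+1}-p_j$ lie in $M(p_j)$. This proves \eqref{e:chain}.

It remains to arrange (A4). Let $s_1\ge\dots\ge s_n$ be the semi-axes of the John ellipsoid of $\pi M(p_j)$. They do not depend on the coordinates, and
\[
 |\Sigma_{\gamma_j}|\le C\max_{0\le i\le n}r^{n-i}s_1\cdots s_i .
\]
Let $\omega_i$ be the Jacobian of the orthogonal projection from the span of the $i$ longest axes onto the span of the last $i$ coordinate vectors. The projection of $\pi\Pi_{\gamma_j}$ onto the latter space has volume at least $c\,\omega_is_1\cdots s_i$. By triangularity, this volume equals $2^i\prod_{l>n-i}2^{-a_l}$. Hence
\[
 |\Sigma_{\gamma_j}|\le CV_D/\min_{1\le i\le n}\omega_i .
\]

Now choose the coordinates uniformly at random. Then $\omega_i$ is distributed as the absolute value of an $i\times i$ minor of a Gaussian $n\times i$ matrix, divided by the volume spanned by its columns. So $\mathbb P(\omega_i\le\eta)\le C\eta^{c}$ for some $c>0$. Since $J\le N$, we may choose $\kappa=N^{O(1)}$, independently of $L$, so that (A4) holds at all levels with probability at least $1/2$. Among $\lceil\log_2|X|\rceil+1$ independent choices of coordinates, with positive probability every $x\in X$ has a good one.
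\end{proof}

\section{The number of boxes near a hyperplane: the proof of Lemma~\ref{l:list}}\label{s:count}

\subsection{A consequence of polynomial approximation}

A cap of $E$ can be much larger than the Macbeath region at one of its points. Smoothness prevents this within horizontal distance $r$ of the point.

\begin{lemma}\label{l:localcap}
Let $\ell\in Y$ and $H\ge\delta$. Suppose $p,p'\in E$ satisfy $\dep(p)>0$, $\sigma_\ell(p)\le H$, $\sigma_\ell(p')\le H$, $|\pi p|\le3$ and $|\pi p'-\pi p|_\infty\le2r$. Then
\[
 p'-p\in\frac{CH}{\dep(p)}\,M(p).
\]
\end{lemma}

\begin{proof}
Put $\psi=f-\ell$, $x=\pi p$, $x'=\pi p'$ and $x''=2x-x'\in\B_4$. By convexity, $0\le\psi\le H$ on the segment $[x,x']$. On $[x'',x']$, the function $\psi$ is within $\delta$ of a polynomial of degree at most $k$. A polynomial of degree at most $k$ that is bounded by $2H$ on an interval is bounded by $C_kH$ on the doubled interval. Hence $\psi(x'')\le CH$.

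For $0\le\theta\le1$, the point $p+\theta(p'-p)$ lies in $E$. Moreover,
\[
 \dep\big(p-\theta(p'-p)\big)\ge\sigma_\ell(p)-\theta H-\psi(x)-\theta\psi(x'')\ge\dep(p)-C\theta H .
\]
Take $\theta=\dep(p)/(CH)$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{l:integral} and~\ref{l:list}}

\begin{proof}[Proof of Lemma~\ref{l:integral}]
We use the universal self-concordant barrier of Nesterov and Nemirovskii \cite[Theorems~2.1.1 and~2.5.1, Proposition~2.3.2]{NN94}. This is a smooth, strictly convex function $\Psi$ on the interior of $\Omega$ such that, for every interior point $y$,
\[
 \{v:\ \langle\nabla^2\Psi(y)v,v\rangle<1\}\subset\Omega-y,\qquad\langle\nabla\Psi(y),y'-y\rangle\le C_n\quad\text{for all }y'\in\Omega .
\]
The first property gives $\det\nabla^2\Psi(y)\ge c_n|M_\Omega(y)|^{-2}$. The second gives $|\nabla\Psi(y)|\le C_n/\dist(y,\partial\Omega)$. Since $\nabla\Psi$ is injective, the integral of $\det\nabla^2\Psi$ over $\{\dist(y,\partial\Omega)\ge\rho\}$ is at most the volume of a ball of radius $C_n/\rho$.
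\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:list}]
Write $\cL=\cL_{j,D}(\ell)$, $h=h_j$ and $H=2Lh$. We apply Lemma~\ref{l:integral} to the thickened shadow of a cap,
\[
 \Omega=\{x\in\B_4:\ f(x)-\ell(x)\le H\}+[-r,r]^n .
\]
For $\gamma\in\cL$ we have $0\le\sigma_\ell\le H$ on the box of $\gamma$, so $\pi c_\gamma+\Sigma_\gamma\subset\Omega$. Put $W_\gamma=\pi c_\gamma+\frac12\Sigma_\gamma$. Every point of $W_\gamma$ is at distance at least $r/2$ from $\partial\Omega$.

For $y\in W_\gamma$, choose $p_\gamma\in c_\gamma+\frac12\Pi_\gamma$ with $|\pi p_\gamma-y|_\infty\le r/2$. Then $|\pi p_\gamma|\le3$ and $\dep(p_\gamma)\ge h/2$. By \eqref{e:M2} and Lemma~\ref{l:chain}(a),
\[
 \tfrac12\Pi_\gamma\subset M(p_\gamma)\subset C\Pi_\gamma .
\]
Lemma~\ref{l:localcap} and \eqref{e:M2} now show that every $p'\in E$ with $\sigma_\ell(p')\le H$ and $|\pi p'-y|_\infty\le r$ satisfies
\begin{equation}\label{e:near}
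 p'\in c_\gamma+CL\,\Pi_\gamma,\qquad M(p')\subset CL\,\Pi_\gamma .
\end{equation}

This has two consequences. First, suppose that also $y\in W_{\gamma'}$ with $\gamma'\in\cL$. Apply \eqref{e:near} with $p'=p_{\gamma'}$, and then with the roles of $\gamma$ and $\gamma'$ exchanged. We obtain $\gamma'\gamma^{-1}\in\cG_{CL}$. By Lemma~\ref{l:frames}(b), the sets $W_\gamma$ have overlap at most $CL^C$.

Second, we claim that
\begin{equation}\label{e:shadow}
 M_\Omega(y)\subset CL\,\Sigma_\gamma\qquad\text{for }y\in W_\gamma .
\end{equation}
If $y\pm v\in\Omega$, there are points $p_\pm\in E$ with $\sigma_\ell(p_\pm)\le H$ and $|\pi p_\pm-(y\pm v)|_\infty\le r$. Their midpoint $p'$ satisfies \eqref{e:near}, and $\frac12(p_+-p_-)\in M(p')$. Thus $v\in CL\,\pi\Pi_\gamma+[-r,r]^n$, which proves \eqref{e:shadow}.

We have $|W_\gamma|=2^{-n}|\Sigma_\gamma|$ and $|\Omega|\le C$. The overlap bound, \eqref{e:shadow} and Lemma~\ref{l:integral} give
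\[
 \sum_{\gamma\in\cL}|\Sigma_\gamma|\le CL^C,\qquad\sum_{\gamma\in\cL}\frac1{|\Sigma_\gamma|}\le CL^Cr^{-n}.
\]
The Cauchy--Schwarz inequality yields $|\cL|\le CL^Cr^{-n/2}$. The second sum and (A4) yield $|\cL|\le CL^C\kappa V_Dr^{-n}$.
\end{proof}

\section{Keys and tables: the proofs of Lemmas~\ref{l:transfer} and~\ref{l:lookup}}\label{s:guess}

\subsection{Boolean functions and the Hamming distance}

Let $\dd$ denote the Hamming distance. In the next lemma, $u$ is a string that depends on the row, and $u'$ is one that depends on the column.

\begin{lemma}\label{l:boolean}
\begin{enumerate}[(a)]
\item If $\phi$ is simple, there is $w=N^{O(1)}$ such that
\[
 \rk\big(w\,\dd(u,u')-\dd(\phi(u),\phi(u'))\big)\le N^{O(1)} .
\]
\item For every function $\tau:\{0,1\}^{2a}\to\{0,1\}$,
\[
 \rk\big(\dd(u,u')-|\tau(u)-\tau(u')|\big)\le2^{a+2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider a gate with inputs $\alpha,\beta$ and output $\zeta$, and use primes for the values computed from $u'$. The kernel $|\alpha-\alpha'|+|\beta-\beta'|-|\zeta-\zeta'|$ is nonnegative. It depends on the row only through $(\alpha,\beta)$, so its nonnegative rank is at most four. Sum over all gates of all the formulas. The sum telescopes to
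\[
 \sum_iw_i|u_i-u_i'|-\dd(\phi(u),\phi(u')),
\]
where $w_i$ is the number of leaves labelled by the $i$-th bit. Each $|u_i-u_i'|$ has nonnegative rank at most two, so we may take $w=\max_iw_i$.

(b) Split $u=(u_1,u_2)$ into halves. Put $\tau_0=\tau(u)$, $\tau_1=\tau(u_1,u_2')$ and $\tau_2=\tau(u')$. The kernel is the sum of the nonnegative kernels
\[
 \dd(u_2,u_2')-|\tau_0-\tau_1|,\qquad\dd(u_1,u_1')-|\tau_1-\tau_2|,\qquad|\tau_0-\tau_1|+|\tau_1-\tau_2|-|\tau_0-\tau_2| .
\]
The first depends on the column only through $u_2'$. The second depends on the row only through $u_1$, and the third only through $(u_1,\tau_0)$.
\end{proof}

\subsection{Changing the key}

Revealing two keys at once would square the number of rectangles. We therefore exchange them $\lambda$ bits at a time. Since $\phi$ need not be injective, the intermediate lists must contain partial strings.

\begin{proof}[Proof of Lemma~\ref{l:transfer}]
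\textbf{Step 1. Schemes with patterns.} Give the row the string
\[
 \bar u=(u,\ \hh(u),\ v,\ \hh'(v)),\qquad v=\phi(u),
\]
and let $I$ be its length. A \emph{pattern} assigns values to some of the $I$ positions. Consider a set $S$ of key positions and, for each column, a family $\cF(y)$ of pairwise inconsistent patterns. Suppose that each assignment of $S$ is consistent with at most $2t$ of them.

These data define a scheme as before. The row reveals its bits in $S$, and then the first conflicting position of each pair of surviving patterns. The guess is the unique pattern consistent with the revealed bits, or $\perp$. The penalty is the number of positions where the guess contradicts $\bar u$, or $1$ if the guess is $\perp$. All our patterns will assign the block $v$, so we can evaluate $F$ at the guess.

Consider two such schemes, $(S_1,\cF_1)$ and $(S_2,\cF_2)$, and suppose that every pattern of $\cF_1(y)$ extends a pattern of $\cF_2(y)$. Let $F_i$ be the value of $F$ at the $i$-th guess, and let $H_i$ be the $i$-th penalty. We claim that, if $|S_1\cup S_2|\le b+\lambda$, then
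\begin{equation}\label{e:onestep}
 F_1+(2\theta+I\mu)H_1\succeq F_2+\mu H_2 .
\end{equation}

The common refinement of the two schemes has $2^{b+\lambda}N^{O(1)}$ rectangles. Split each one into two cases, according to the column.

In the first case, the first guess is a pattern consistent with all bits revealed in both schemes. The pattern of $\cF_2(y)$ that it extends is then the second guess. Hence $F_1=F_2$, and $H_1-H_2$ counts contradictions in the remaining positions. Both $H_1-H_2$ and $H_2$ have nonnegative rank at most $2I$.

In the second case, the first guess is $\perp$, or it contradicts a revealed bit. The revealed bits are the same for all rows of the rectangle, so $\rk(H_1-1)\le2I$. The difference in \eqref{e:onestep} equals
\[
 (\theta+F_1)+(\theta-F_2)+\mu(I-H_2)+(2\theta+I\mu)(H_1-1).
\]
By Lemma~\ref{l:rank}(a), each term has nonnegative rank $N^{O(1)}$. This proves \eqref{e:onestep}.

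\medskip\noindent\textbf{Step 2. The intermediate schemes.} For $a=0,\lambda,2\lambda,\dots,b$, let $S_a$ consist of the first $a$ bits of $\hh'(v)$ and the first $b-a$ bits of $\hh(u)$. Put $G_a=2^{b-a-\lambda}$. Call a value of $\phi$ \emph{heavy} if more than $G_a$ members of $\cL(y)$ take it. Call a member \emph{light} if its value is not heavy. The family $\cF_a(y)$ consists of the full strings $\bar u$ of the light members, and of the patterns $(v,\hh'(v))$ of the heavy values.

These patterns are pairwise inconsistent. Since $G_a$ decreases with $a$, every pattern of $\cF_a(y)$ extends a pattern of $\cF_{a+\lambda}(y)$. At $a=0$ nothing is heavy, and at $a=b$ every value is heavy.

Let us check that $S_a$ is a valid key. Fix $y$ and an assignment of $S_a$, and put $m=2^{b-2\lambda}$. There are fewer than $m/G_a=2^{a-\lambda}$ heavy values. So the probability that $t$ of them are consistent with the assignment is at most $2^{-\lambda t}$.

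Next, consider a set of $t$ light members on which $\phi$ takes $i$ values. It is consistent with the assignment with probability $2^{-ai-(b-a)t}$, and there are at most $m^i(tG_a)^{t-i}$ such sets. Summing over $i$, we obtain the bound
\[
 \sum_{i=1}^t(m2^{-b})^i\,\big(tG_a2^{-(b-a)}\big)^{t-i}\le t^{t+1}2^{-\lambda t}.
\]
A union bound over $a$, $y$ and the assignments shows that all the keys are valid, outside an event of probability $\delta^{\eps t-C}$.

\medskip\noindent\textbf{Step 3. Conclusion.} The scheme with $a=b$ is $(\phi(u),\phi(\cL),\hh')$. The scheme with $a=0$ makes the same guess as $(u,\cL,\hh)$, and its penalty is $\preceq N^{O(1)}H$ by Lemma~\ref{l:boolean}(a). We chain \eqref{e:onestep} over the $b/\lambda=O(1)$ steps. This proves the lemma for keys of length $b$.

For a shorter key, make one more step, in which the patterns are kept and the key is cut to $b'$ bits. This key is valid by the estimate used above for the heavy values.
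\end{proof}

\subsection{Consulting a table}

\begin{proof}[Proof of Lemma~\ref{l:lookup}]
Apply Lemma~\ref{l:boolean}(a) on each rectangle of the scheme. It reduces the claim to showing, for each $q=q_i$, that
\begin{equation}\label{e:onequery}
 N^{O(1)}H\succeq\dd\big(\tau(q(u)),\tau(q(u'))\big),
\end{equation}
where the right side is taken to be zero if $u'=\perp$.

Let $\hh'$ be a new hash, and put $b'=\lceil\log_2m\rceil+2\lambda\le b$. Consider the scheme for $v=q(u)$ with lists $q(\cL)$, hash $\hh'$ and key length $b'$. Let $v'$ and $H'$ be its guess and penalty. The function $F=-\dd(\tau(v),\tau(v'))$, extended by zero at $\perp$, is $O(N)$-bounded. By Lemma~\ref{l:transfer}, the relation \eqref{e:onequery} will follow if we show that
\begin{equation}\label{e:shortkey}
 \mu H'\succeq\dd(\tau(v),\tau(v'))\qquad\text{for some }\mu=N^{O(1)}.
\end{equation}

Let $a\ge0$ be the least integer with $2^{b'+2a}\ge2^\lambda|Z|$. Sort $Z$ into buckets according to the first $b'+2a$ bits of $\hh'$. Outside an event of probability $2^{b'+2a-\lambda t}$, every bucket has fewer than $t$ elements. Let $\mathcal B(v)$ be the string that lists the pairs $(z,\tau(z))$ for all $z$ in the bucket of $v$. Then $\tau(v)$ is a simple function of $(v,\mathcal B(v))$.

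Fix a rectangle of the scheme, and discard the columns with $v'=\perp$. On what remains, $\hh'(v)$ and $\hh'(v')$ begin with the same fixed $b'$ bits. So each bit of $\mathcal B$ is a function of the next $2a$ bits of the hash, and these bits are counted in $H'$. We apply Lemma~\ref{l:boolean}(b) to each bit of $\mathcal B$, and then Lemma~\ref{l:boolean}(a) to $\tau$. This gives \eqref{e:shortkey} on the rectangle, with rank $N^{O(1)}2^a$.

There are $2^{b'}N^{O(1)}$ rectangles, and
\[
 2^{b'+a}\le C\,2^{2\lambda}\big(m+\sqrt{m|Z|}\big)\le C\,2^{5\lambda}r^{-n/2}.
\]
This proves \eqref{e:shortkey}.
\end{proof}

\section{The lower bound}\label{s:lower}

We first bound the number of essentially different polytopes with small extension complexity, following \cite{Rot13}.

\begin{lemma}\label{l:count}
Let $R\ge2$ and $0<\delta<1$. The polytopes $P\subset B(0,3)\subset\R^d$ with $\xc(P)\le R$ can be split into at most $\exp(CR^2\log(R/\delta))$ classes, each of Hausdorff diameter at most $\delta$.
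\end{lemma}

\begin{proof}
Let $P$ be such a polytope. Linear programming duality gives a factorization
\[
 h_P(\omega)-\omega\cdot z=\langle a(z),b(\omega)\rangle,\qquad z\in P,\quad|\omega|=1,
\]
with $a(z),b(\omega)\in\R_+^R$. Each product $a_ib_i$ is at most $6$. After discarding zero terms and rescaling, we may assume $a_i\le1$ and $b_i\le6$.

Consider the vectors $W(\omega)=(h_P(\omega),\omega,b(\omega))$. Among them, choose a basis $W(\omega_1),\dots,W(\omega_l)$ of their span whose volume is at least half of the supremum. Then $l\le R+d+1$. By Cramer's rule, every $W(\omega)$ is a combination of the basis with coefficients in $[-2,2]$. Round the basis vectors to the grid of mesh $\eta$, and let the result define the class of $P$. There are at most $(C/\eta)^{CR^2}$ classes.

Suppose $P'$ is in the same class, with factors $a',b'$, and let $z\in P'$. Then
\[
 |h_P(\omega_i)-\omega_i\cdot z-\langle a'(z),b(\omega_i)\rangle|\le CR\eta\qquad\text{for }1\le i\le l .
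\]
Taking linear combinations gives $\omega\cdot z\le h_P(\omega)+CR^2\eta$ for every unit vector $\omega$. By symmetry, $d_H(P,P')\le CR^2\eta$. It remains to choose $\eta=\delta/(CR^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
For each $j\ge1$, choose at least $c2^{jn}$ standard smooth bumps $\psi_{ji}$ on the unit sphere, of height one and width $c2^{-j}$, with well separated supports. Let $\xi_{ji}$ be independent fair bits. Let $K$ be the body with radial function
\[
 1+c\sum_{j\ge1}A_j\sum_i\xi_{ji}\psi_{ji},\qquad A_j=j^{-2}2^{-js}.
\]
The series converges in $C^s$ and in $C^2$. If $c$ is small, $K$ is convex and has positive curvature.

Fix $j$, and condition on the bits at all other scales. The remaining choices give at least $2^{c2^{jn}}$ bodies. Their mutual Hausdorff distances exceed $3\delta_j$, where $\delta_j=c'A_j$. Polytopes within distance $\delta_j$ of two different bodies therefore lie in different classes of Lemma~\ref{l:count}. Hence
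\[
 \mathbb P\big(\xc_{\delta_j}(K)\le R\big)\le\exp\big(CR^2\log(R/\delta_j)\big)\,2^{-c2^{jn}}.
\]
For $R=2^{jn/2}/j$ and large $j$, these probabilities are summable. By the Borel--Cantelli lemma, there is a body $K$ such that, for all large $j$,
\begin{equation}\label{e:lowerj}
 \xc_\delta(K)\ge2^{jn/2}/j\qquad\text{whenever }\delta\le\delta_j .
\end{equation}
Choosing $j$ with $\delta_{j+1}<\delta\le\delta_j$ proves the first assertion.

For the second assertion, take $A_j=j^{-2}2^{-js_j}$, where $2\le s_j\le\sqrt j+2$ and $s_j$ is nondecreasing and tends to infinity. The boundary is now $C^\infty$. Since $\log(1/\delta_j)=O(j^{3/2})$, the same argument gives \eqref{e:lowerj}. If $s_j$ grows slowly enough, then $\log\varphi(\delta)\le o(j)$ for $\delta_{j+1}<\delta\le\delta_j$, and so $\xc_\delta(K)\ge\varphi(\delta)$ for all small $\delta$.
\end{proof}

\end{document}
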